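\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\des}{des}
\DeclareMathOperator{\capa}{cap}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\bF}{\mathbf{F}}

\title{Capacity and Error Exponent of Coxeter Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
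We prove that Coxeter codes with bounded labels, which include the codes of the symmetric groups and of all other Weyl groups, achieve the capacity of every binary memoryless symmetric channel under block decoding. At every rate below capacity their block error probability is $Z^{(1+o(1))d}$, where $d$ is the minimum distance and $Z$ is the Bhattacharyya parameter of the channel. The proof rests on a finite-length error bound for an arbitrary transitive code in terms of the rate of a Schur product. This bound needs no double transitivity. It also shows that Berman codes achieve capacity on these channels and that quantum Coxeter codes achieve the hashing bound.
\end{abstract}

\maketitle

\section{Introduction}
To a finite Coxeter system $(W,S)$ of rank $m=|S|$, Coble and Barg \cite{CB} attached a nested sequence of binary linear codes of length $N=|W|$. With $W_J$ denoting the subgroup generated by $J\subseteq S$, the \emph{Coxeter code} of order $r\in\{0,\dots,m\}$ is
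\[
C_W(r):=\Span_{\FF_2}\{\1_{wW_J}: w\in W,\ J\subseteq S,\ |J|=m-r\}.
\]
For $W=\ZZ_2^m$ this is the Reed--Muller code $RM(r,m)$. The dimension of $C_W(r)$ was found in \cite{CB}, and Barg, Gashi and Xu \cite{BGX} proved that its minimum distance is
\begin{equation}\label{eq:dist}
d_r=\min_{J\subseteq S,\ |J|=m-r}|W_J|.
\end{equation}

The importance of Reed--Muller codes for communication comes from their performance under random noise, which far exceeds what their distance guarantees. They achieve capacity on the erasure channel \cite{KKMPSU} and on all binary memoryless symmetric (BMS) channels. The latter was proved by Reeves and Pfister \cite{RP} for the bit error probability and by Abbe and Sandon \cite{AS} for the block error probability. These proofs use the doubly transitive action of the affine group, and Coxeter codes in general admit no doubly transitive group (Remark~\ref{rem:sym}). Weaker symmetry is known to suffice for erasures \cite{KCP,NK}, and products of Reed--Muller codes were treated on BMS channels in \cite{PR}. We are not aware of an earlier capacity result for Coxeter codes outside the Reed--Muller case, even for erasures.

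We prove that Coxeter codes achieve capacity, and that the distance \eqref{eq:dist} governs their error probability at all rates below it. For a BMS channel $Q$, let $\capa(Q)$ be its capacity in bits, let $Z(Q)$ be its Bhattacharyya parameter, and let $P_B(C,Q)$ be the block error probability of a code $C$ under maximum-likelihood decoding. The \emph{labels} of $(W,S)$ are the orders of the products $st$ with $s,t\in S$. They are at most $6$ for every Weyl group, and for every irreducible finite Coxeter group of rank at least $3$.

\begin{theorem}\label{thm:main}
Fix a BMS channel $Q$ with $0<\capa(Q)<1$, a number $\varepsilon>0$, and an integer $M$. Let $(W,S)$ be a finite Coxeter system of rank $m$ with labels at most $M$, and let $r\ge0$ be such that the rate of $C_W(r)$ is at most $\capa(Q)-\varepsilon$. Then
\[
P_B(C_W(r),Q)=Z(Q)^{(1+o(1))d_r}\longrightarrow 0\qquad\text{as }m\to\infty,
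\]
uniformly in $W$ and $r$.
\end{theorem}

Consecutive rates differ by $O(1/\sqrt m)$, so every rate below capacity can be approached. For example, for odd $m$ the symmetric group $S_{m+1}$ gives a self-dual code of length $(m+1)!$ whose distance is only $2^{(m+1)/2}=N^{o(1)}$. On a binary symmetric channel with any crossover probability $0<p\le 0.11$, its block error probability is $(4p(1-p))^{(1+o(1))2^{(m-1)/2}}$. To our knowledge, the exact exponent is new also for Reed--Muller codes.

The main step is a statement about general codes. For codes $C,A$ of equal length, the \emph{Schur product} $C\odot A$ is the span of the coordinatewise products of their words. We write $A^{\odot k}$ for the $k$-fold product, with $A^{\odot0}$ the repetition code, and $R(\cdot)$ for the rate. Call $A$ \emph{separating} if it contains the all-ones word and any two distinct coordinates differ in some word of $A$.

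\begin{theorem}\label{thm:schur}
Let $C$ be a transitive binary linear code of length $N$, and let $A$ be a separating linear code of the same length. For every BMS channel $Q$ and every integer $k\ge0$, each bit of the transmitted codeword can be recovered with error probability at most
\[
p_k:=\exp\Bigl(-2^{k-1}\bigl(\capa(Q)-R(C\odot A^{\odot k})\bigr)\Bigr).
\]
In particular, $P_B(C,Q)\le Np_k$.
\end{theorem}

Thus a sequence of transitive codes achieves capacity as soon as $2\log_2\log_2N$ multiplications by a separating code change its rate by $o(1)$.

To prove Theorem~\ref{thm:schur}, we cut the coordinates into the fibers of $k$ random words of $A$ (Sec.~\ref{sec:fiber}) and let all fibers through a coordinate vote on its value (Sec.~\ref{sec:capacity}). Voting over weakly overlapping subsets is the camellia boosting method of Abbe and Sandon \cite{AScam}, to which we add two things. First, the subsets come from multiplication, so that symmetry is no longer needed to control their overlaps. Second, we bound the votes by Finner's inequality \cite{Fin} in place of a variance computation. The bit error probability then becomes doubly exponentially small in $k$, and a union bound gives the block error probability. For Reed--Muller codes this removes the weight enumerator argument of \cite{AS,PR}. The exponent is determined in Sec.~\ref{sec:exponent}. In Sec.~\ref{sec:other} we treat Berman codes, quantum Coxeter codes, and codes with no symmetry.

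\section{Preliminaries}
A code is a subspace $C\subseteq\FF_2^\Omega$, where $|\Omega|=N$. It is \emph{transitive} if the permutations of $\Omega$ that preserve it act transitively. For $F\subseteq\Omega$, we write $C|_F$ for the projection of $C$ onto $F$, padded with zeros to length $N$. The binary entropy function is denoted by $h$.

Let $\des(w)$ be the number of $s\in S$ for which $ws$ is shorter than $w$, and let $\sigma^2$ be the variance of $\des(w)$ for a uniformly random $w\in W$. Put $C_W(-1)=0$, $C_W(r)=\FF_2^W$ for $r>m$, and $R_r=R(C_W(r))$. We rely on the following known facts.
\begin{itemize}
\item[(C1)] \cite[Sec.~2.4]{BB} For $J,K\subseteq S$, the intersection of $W_J$ and $W_K$ is $W_{J\cap K}$.
\item[(C2)] \cite{CB} The codes $C_W(r)$ increase with $r$. They are invariant under left multiplication, hence transitive. Moreover, $C_W(r)^\perp=C_W(m-r-1)$, $d_r\ge2^{m-r}$, and $R_r=\Pr(\des(w)\le r)$.
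\item[(C3)] \cite{Bre,SV} The polynomial $\sum_wz^{\des(w)}$ has $m$ negative real roots. Hence $\des(w)$ is distributed as a sum of $m$ independent Bernoulli variables.
\item[(C4)] \cite[Thm.~4.1]{KS} The mean of $\des(w)$ is $m/2$. Its variance is a sum over the irreducible components of $W$. A component of rank $1$ contributes $1/4$, and a component of rank $n\ge2$ with largest label $\mu$ contributes $(n-2)/12+1/\mu$.
\item[(C5)] \cite[App.~A1]{BB} By the classification, the Coxeter graph is a forest of maximum degree at most $3$. If the labels are at most $M$, then $\log N=O_M(m\log m)$.
\end{itemize}

\begin{lemma}\label{lem:rates}
For $k\ge0$ we have $R_{r+k}-R_r\le k/\sigma$. If the labels are at most $M$, then $m/(2\max(M,6))\le\sigma^2\le m/4$.
\end{lemma}
\begin{proof}
Let $p_1,\dots,p_m$ be the means of the variables in (C3). For $|\theta|\le\pi$, the characteristic function of their sum has modulus
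\[
\prod_j\bigl(1-4p_j(1-p_j)\sin^2(\theta/2)\bigr)^{1/2}\le e^{-2\sigma^2\theta^2/\pi^2}.
\]
By Fourier inversion, every value of $\des(w)$ has probability at most $\sqrt{\pi/8}/\sigma\le1/\sigma$. This proves the first claim. The second follows from (C4) and (C3).
\end{proof}

After its output is replaced by a sufficient statistic, every BMS channel has the following form \cite[Ch.~4]{RU}. The input $x\in\FF_2$ is mapped to $(-1)^xT$, where the noise $T\in[-1,1]$ is independent of $x$ and, given $|T|=\theta>0$, is positive with probability $(1+\theta)/2$. The likelihood of $x$ given the output $y$ is proportional to $1+(-1)^xy$, and
\[
\capa(Q)=1-\EE\,h\bigl(\tfrac{1+T}2\bigr),\qquad Z(Q)=\EE\sqrt{1-T^2}.
\]
Throughout, $X$ is a uniformly random word of the code under discussion and $Y$ is the channel output. Besides Hoeffding's inequality, we use three probabilistic facts.
\begin{itemize}
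\item[(P1)] \cite{Fin} Let $(\xi_j)$ be a finite family of independent random variables. For each set $B$ of indices, let $f_B$ be a bounded positive function of $(\xi_j)_{j\in B}$ and let $\alpha_B\ge0$. If $\sum_{B\ni j}\alpha_B\le1$ for every $j$, then $\EE\prod_Bf_B^{\alpha_B}\le\prod_B(\EE f_B)^{\alpha_B}$. (This follows by applying H\"older's inequality to one variable at a time.)
\item[(P2)] \cite[Thm.~6.6]{Tal} Let $u$ be a random vector with independent entries in $[-1,1]$. Let $\Phi$ be convex or concave, and $\kappa$-Lipschitz in the Euclidean norm. Then $\Phi(u)$ deviates from its median by $s$ or more with probability at most $4e^{-s^2/(16\kappa^2)}$.
\item[(P3)] \cite{Che,RU} A given word at distance $d$ from the transmitted one is at least as likely as the transmitted one with probability at most $Z(Q)^d$. If $0<Z(Q)<1$, the repetition code of length $d$ has error probability $Z(Q)^{(1+o(1))d}$ as $d\to\infty$.
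\end{itemize}

\section{Fiber codes}\label{sec:fiber}
Let $A\subseteq\FF_2^\Omega$ be a separating code. We regard a tuple $a=(a_1,\dots,a_k)\in A^k$ as a map $a:\Omega\to\FF_2^k$, and we denote by $F_a(i)$ the fiber of $a$ that contains $i$.

\begin{definition}
The \emph{fiber code} of a code $C\subseteq\FF_2^\Omega$ with respect to $a$ is $C^a:=\bigoplus_FC|_F$, where $F$ runs over the fibers of $a$. The \emph{projection} of a word $c$ along $a$ is the function
\[
\pi_a(c):\FF_2^k\to\FF_2,\qquad b\mapsto\sum_{i:\,a(i)=b}c_i.
\]
\end{definition}

The map $\pi_a$ is an analogue of the shadow projection of \cite{BGX}, with fibers in place of cosets.

\begin{proposition}\label{prop:fiber}
Let $C\subseteq\FF_2^\Omega$ be a code.
\begin{enumerate}
\item[{\rm(a)}] If $i\ne j$ and $a\in A^k$ is uniformly random, then $\Pr(j\in F_a(i))=2^{-k}$.
\item[{\rm(b)}] For every $a\in A^k$ we have $C\subseteq C^a\subseteq C\odot A^{\odot k}$.
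\item[{\rm(c)}] If $1\le n\le k$ and $C$ is orthogonal to $A^{\odot(n-1)}$, then $\pi_a(C)\subseteq RM(k-n,k)$.
\end{enumerate}
\end{proposition}
\begin{proof}
The sum of the $i$th and $j$th coordinates is a nonzero linear form on $A$, so it vanishes on exactly half of $A$. This gives (a).

The indicator of the fiber $F=a^{-1}(b)$ is $\prod_{l=1}^k(a_l+b_l+1)$. It lies in $A^{\odot k}$, because $A$ contains the all-ones word. Hence $C|_F=\{c\odot\1_F:c\in C\}\subseteq C\odot A^{\odot k}$. Since also $c=\sum_Fc\odot\1_F$, we obtain (b).

If $f$ is a polynomial of degree at most $n-1$ in $k$ variables, then $f\circ a\in A^{\odot(n-1)}$. Therefore $\sum_bf(b)\pi_a(c)(b)=\sum_if(a(i))c_i=0$ for $c\in C$. So $\pi_a(c)$ lies in $RM(n-1,k)^\perp=RM(k-n,k)$, which is (c).
\end{proof}

Coble and Barg \cite{CB} showed that $C_W(r)\odot C_W(k)\subseteq C_W(r+k)$. In fact equality holds.

\begin{proposition}\label{prop:poly}
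The code $A=C_W(1)$ is separating, and $C_W(r)=A^{\odot r}$ for all $r\ge0$.
\end{proposition}
\begin{proof}
The code $A$ is spanned by the indicators of the cosets $wW_{S\setminus\{s\}}$, and it contains the all-ones word. If $r$ such cosets have a common element $w$, then by (C1) their intersection is $wW_{S\setminus K}$ for some $K$ with $|K|\le r$. Hence $A^{\odot r}\subseteq C_W(r)$. Conversely,
\[
\1_{wW_{S\setminus K}}=\prod_{s\in K}\1_{wW_{S\setminus\{s\}}}.
\]
This gives equality for $r\le m$, and so for all $r$. Taking $K=S$ shows that $A$ distinguishes $w$ from every other element.
\end{proof}

In other words, $C_W(r)$ consists of the polynomials of degree at most $r$ in the indicators of the maximal standard cosets. This is a polynomial description of the kind asked for in \cite[Sec.~6]{BGX}. Its variables are those of the Stanley--Reisner ring of the Coxeter complex; cf.\ \cite{GS}.

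\begin{remark}\label{rem:sym}
A doubly transitive code with distance $d$ and dual distance $d^\perp$ satisfies $(d-1)(d^\perp-1)\ge N-1$. Indeed, a minimum-weight word through $i$ must meet a random minimum-weight dual word through $i$ a second time, and the latter contains each $j\ne i$ with probability $(d^\perp-1)/(N-1)$. For odd $m\ge3$, the self-dual code of $S_{m+1}$ violates this inequality.

Nor can standard cosets replace the fibers. A coset of rank $m-k$ through $w$ contains $ws$ for all but $k$ generators $s$, so Proposition~\ref{prop:fiber}(a) fails badly for them when $k=o(m)$.
\end{remark}

\section{Capacity of Coxeter codes}\label{sec:capacity}
We first show that a fiber carries some information about a typical bit in it, and then that the fibers through a bit together determine it.

\subsection{Votes from fibers}
Let $C\subseteq\FF_2^\Omega$ be any code. For $i\in F\subseteq\Omega$, the \emph{vote of $F$ at $i$} is
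\[
v_{i,F}(y):=\frac{\sum_{c\in C}(-1)^{c_i}\prod_{j\in F\setminus\{i\}}(1+(-1)^{c_j}y_j)}{\sum_{c\in C}\prod_{j\in F\setminus\{i\}}(1+(-1)^{c_j}y_j)},
\]
with $0/0=0$. Thus $v_{i,F}(Y)=\EE[(-1)^{X_i}\mid Y_{F\setminus\{i\}}]$ is the extrinsic conditional mean used in \cite{RP}. We put $q_{i,F}:=\EE\,v_{i,F}(Y)^2$. If $\mathbf T=(T_j)_{j\in\Omega}$ is the noise vector, the substitution $c\mapsto c+X$ in both sums gives
\begin{equation}\label{eq:gauge}
(-1)^{X_i}v_{i,F}(Y)=v_{i,F}(\mathbf T).
\end{equation}
The first lemma is a quantitative form of \cite[Lemma~1]{AScam}.

\begin{lemma}[Weak votes]\label{lem:weak}
For every $F\subseteq\Omega$,
\[
\sum_{i\in F}q_{i,F}\ \ge\ |F|\capa(Q)-I(X_F;Y_F)\ \ge\ |F|\capa(Q)-\dim C|_F.
\]
\end{lemma}
\begin{proof}
Order $F$, and let $Y_{<i}$ denote the outputs in $F$ that precede $i$. Given $X_i$, the output $Y_i$ is independent of all other inputs and outputs. The chain rule therefore gives
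\[
I(X_F;Y_F)=\sum_{i\in F}I(X_i;Y_i\mid Y_{<i})=\sum_{i\in F}\bigl(I(X_i;Y_i)-I(Y_i;Y_{<i})\bigr).
\]
We claim that the $i$th summand is at least $\capa(Q)-q_{i,F}$. If $X_i$ is identically zero, the summand is $0$ and $q_{i,F}=1$. Otherwise $X_i$ is uniform, so $I(X_i;Y_i)=\capa(Q)$. By data processing and the inequality $h(p)\ge4p(1-p)$,
\[
I(Y_i;Y_{<i})\le I(X_i;Y_{F\setminus\{i\}})=1-\EE\,h\Bigl(\frac{1+v_{i,F}(Y)}2\Bigr)\le q_{i,F}.
\]
This proves the claim and the first inequality. The second holds because $H(X_F)=\dim C|_F$.
\end{proof}

The second lemma is in the spirit of the tail bounds for read-$k$ families \cite{GLSS}.

\begin{lemma}[Amplification]\label{lem:amp}
Let $\bF$ be a random subset of $\Omega$ that contains $i$ and satisfies $\Pr(j\in\bF)\le2^{-k}$ for all $j\neq i$. Put
\[
V_i(y):=\sum_F\Pr(\bF=F)\,v_{i,F}(y),\qquad q_i:=\sum_F\Pr(\bF=F)\,q_{i,F}.
\]
Then $\Pr\bigl((-1)^{X_i}V_i(Y)\le0\bigr)\le\exp(-2^{k-1}q_i)$.
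\end{lemma}
\begin{proof}
Fix $F$ and write $v=v_{i,F}(Y)$. We have $\EE[(-1)^{X_i}\mid v]=v$, so \eqref{eq:gauge} gives
\[
\EE\,e^{-v_{i,F}(\mathbf T)}=\EE\bigl[\cosh v-(-1)^{X_i}\sinh v\bigr]=\EE\bigl[\cosh v-v\sinh v\bigr].
\]
The even function $\cosh v-v\sinh v$ has derivative $-v\cosh v$, so it is at most $1-v^2/2$. Hence the last expectation is at most $e^{-q_{i,F}/2}$.

Now put $\alpha_F=2^k\Pr(\bF=F)$. The variable $v_{i,F}(\mathbf T)$ depends only on the $T_j$ with $j\in F\setminus\{i\}$, and $\sum_{F\ni j}\alpha_F\le1$ for every $j\ne i$. By \eqref{eq:gauge}, Markov's inequality, and (P1),
\[
\Pr\bigl((-1)^{X_i}V_i(Y)\le0\bigr)\le\EE\,e^{-2^kV_i(\mathbf T)}
=\EE\prod_F\bigl(e^{-v_{i,F}(\mathbf T)}\bigr)^{\alpha_F}
\le\prod_Fe^{-\alpha_Fq_{i,F}/2}=e^{-2^{k-1}q_i}.\qedhere
\]
\end{proof}

\subsection{The decoder}
\begin{proof}[Proof of Theorem~\ref{thm:schur}]
Let $G$ be a transitive permutation group that preserves $C$. Choose $a\in A^k$ and $g\in G$ uniformly and independently, and let $\mathcal P$ be the image under $g$ of the partition into fibers of $a$. Let $\bF(i)$ be the block of $\mathcal P$ that contains $i$. By Proposition~\ref{prop:fiber}(a), this random set satisfies the hypothesis of Lemma~\ref{lem:amp}. Let $V_i$ and $q_i$ be as in that lemma. The decoder declares that $X_i=0$ if $V_i(Y)>0$, and that $X_i=1$ otherwise.

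Since $g$ preserves $C$, Proposition~\ref{prop:fiber}(b) gives
\[
\sum_{F\in\mathcal P}\dim C|_F=\dim C^a\le N\,R(C\odot A^{\odot k}).
\]
Summing Lemma~\ref{lem:weak} over the blocks and averaging over $\mathcal P$, we find that
\[
\frac1N\sum_{i\in\Omega}q_i\ \ge\ \capa(Q)-R(C\odot A^{\odot k}).
\]
The distributions of $\mathcal P$ and of $(X,Y)$ are $G$-invariant, so all the $q_i$ are equal. By Lemma~\ref{lem:amp}, each bit is decoded incorrectly with probability at most $p_k$. The whole word is therefore wrong with probability at most $Np_k$, and maximum-likelihood decoding does at least as well.
\end{proof}

\begin{corollary}\label{cor:cap}
Let $(W,S)$ be any finite Coxeter system, let $Q$ be a BMS channel, and suppose that $R_r\le\capa(Q)-\varepsilon$ with $\varepsilon>0$. Then
\begin{equation}\label{eq:cap}
P_B(C_W(r),Q)\le N\exp\bigl(-\tfrac\varepsilon8\,2^{\varepsilon\sigma/2}\bigr),
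\end{equation}
and the bit error probability satisfies the same bound without the factor $N$. If the labels are bounded and $m\to\infty$, the right-hand side tends to zero whenever
\[
\varepsilon\ge\varepsilon_W:=\frac{4\log_2m}{\sigma}=O\Bigl(\frac{\log m}{\sqrt m}\Bigr).
\]
\end{corollary}
\begin{proof}
Take $A=C_W(1)$ and $k=\lfloor\varepsilon\sigma/2\rfloor$. By Proposition~\ref{prop:poly} and Lemma~\ref{lem:rates}, the code $C_W(r)\odot A^{\odot k}=C_W(r+k)$ has rate at most $\capa(Q)-\varepsilon/2$. Theorem~\ref{thm:schur} now gives \eqref{eq:cap}. If $\varepsilon\ge\varepsilon_W$, then $\sigma\le\sqrt m/2$ gives $\frac\varepsilon82^{\varepsilon\sigma/2}\ge m^{3/2}\log_2m$, whereas $\log N=O(m\log m)$ by (C5).
\end{proof}

\begin{remark}\label{rem:labels}
Growing rank alone is not enough. Let $W'$ be the product of $l$ dihedral groups of order $2n$, where $l\to\infty$ and $l/n\to0$, and let $W=\ZZ_2\times W'$. Almost all elements of $W'$ have exactly $l$ descents. So the rate of $C_{W'}(l)$ tends to $1$, while that of $C_W(l)$ tends to $1/2$. The latter code contains all words $(u,u)$ with $u\in C_{W'}(l)$. On an erasure channel with any fixed erasure probability $p>0$, about a fraction $p^2$ of the bits of $u$ are erased in both copies, and decoding fails with probability tending to $1$.
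\end{remark}

\section{Error exponent of Coxeter codes}\label{sec:exponent}
To deduce Theorem~\ref{thm:main} from Corollary~\ref{cor:cap}, we show that decoding errors of weight much larger than $d_r$ are negligible (Proposition~\ref{prop:far}), and that there are few codewords of weight $O(d_r)$ (Proposition~\ref{prop:light}).

\subsection{Errors of large weight}
The following statement is a variant of the sharp threshold theorem of Tillich and Z\'emor \cite{TZ}, in which the weight of the error takes the place of the minimum distance.

\begin{proposition}\label{prop:far}
Let $Q$ be a BMS channel and $0<\eta<\capa(Q)$. There are $\gamma>0$ and a BMS channel $Q'$ with $\capa(Q')\ge\capa(Q)-\eta$ such that the following holds. Every code $C$ with $P_B(C,Q')\le1/16$ has a randomized decoder $\widehat X\in C$ for $Q$ that satisfies
\[
\Pr\bigl(\wt(\widehat X+X)\ge t\bigr)\le4e^{-\gamma t}\qquad\text{for all }t\ge1.
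\]
\end{proposition}
\begin{proof}
We first construct $Q'$. The receiver can round the modulus $\theta>0$ of an output down to a point $\theta'$ of a finite grid, flipping the sign with probability $(1-\theta'/\theta)/2$. This simulates a BMS channel whose noise takes finitely many values. For a fine grid it loses at most $\eta/2$ in capacity. From now on, $T$ and $Y$ refer to this simulated channel.

Let $p$ be the distribution of $T$, and let $b>0$ be the largest value of $|T|$. Then $p(y)\ge p(-y)$ for $y>0$, and $p(b)>p(-b)$. Let $Q'$ be obtained by flipping the sign of the output once more, with a probability $\delta\in(0,1/2)$ so small that $\capa(Q')\ge\capa(Q)-\eta$. Its noise $T'$ has distribution $(1-\delta)p(y)+\delta p(-y)$. Its log-likelihood ratio
\[
\lambda(y)=\log\frac{1+(1-2\delta)y}{1-(1-2\delta)y}
\]
is finite, odd and increasing.

Put $\beta=\delta(p(b)-p(-b))$, and let $T''$ be obtained from $T$ by replacing it with $-b$ with probability $\beta$. For $-b<z\le b$ we have $\sum_{y\ge z}(p(y)-p(-y))\ge p(b)-p(-b)$. Indeed, the terms with $|y|\le-z$ cancel, and the others are nonnegative and include $y=b$. Hence
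\[
\Pr(T'\ge z)\le\Pr(T\ge z)-\beta\le(1-\beta)\Pr(T\ge z)=\Pr(T''\ge z),
\]
that is, $T''$ stochastically dominates $T'$. Let $\mathbf T',\mathbf T''$ be vectors of $N$ independent copies, and consider the decreasing set
\[
\mathcal E=\Bigl\{y\in[-b,b]^\Omega:\ \sum_{j\in\supp c}\lambda(y_j)\le0\text{ for some }c\in C\setminus\{0\}\Bigr\}.
\]
When $\mathbf T'\in\mathcal E$, maximum-likelihood decoding on $Q'$ with random tie-breaking fails with probability at least $1/2$. Therefore
\begin{equation}\label{eq:E}
\Pr(\mathbf T''\in\mathcal E)\le\Pr(\mathbf T'\in\mathcal E)\le2P_B(C,Q')\le1/8.
\end{equation}

Let $\widehat X$ be a codeword $c$ that maximizes $\sum_j(-1)^{c_j}\lambda(Y_j)$, and set $\gamma=\beta^2/64$. We may assume that $t\ge8/\beta^2$ and that $C$ has a word of weight at least $t$, since otherwise the bound is trivial. Put $u_j=\lambda(T_j)/\lambda(b)\in[-1,1]$ and
\[
\Phi(u)=\min_{c\in C,\ \wt(c)\ge t}\ \frac1{\wt(c)}\sum_{j\in\supp c}u_j.
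\]
This function is concave and $t^{-1/2}$-Lipschitz. If $\wt(\widehat X+X)\ge t$, then $\Phi(u)\le0$.

Condition on a value of $u$ with $\Phi(u)\le\beta/2$, and let $c$ attain the minimum. Passing from $\mathbf T$ to $\mathbf T''$ replaces each $u_j$ by $-1$ independently with probability $\beta$. The new average over $\supp c$ has expectation $(1-\beta)\Phi(u)-\beta\le-\beta/2$. By Hoeffding's inequality, it is positive with probability at most $e^{-\beta^2t/8}\le1/2$. So $\mathbf T''\in\mathcal E$ with conditional probability at least $1/2$, and \eqref{eq:E} gives $\Pr(\Phi(u)\le\beta/2)\le1/4$. The median of $\Phi(u)$ therefore exceeds $\beta/2$, and (P2) yields $\Pr(\Phi(u)\le0)\le4e^{-\beta^2t/64}$.
\end{proof}

\subsection{Codewords of small weight}
Let $B_t(C)$ be the number of words of $C$ of weight at most $t$. Part (b) of the next lemma adapts an argument of Kaufman, Lovett and Porat \cite{KLP} for Reed--Muller codes. The projections $\pi_a$ replace their discrete derivatives.

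\begin{lemma}\label{lem:count}
Let $C$ be a code of length $N$, and let $t\ge1$.
\begin{enumerate}
\item[{\rm(a)}] If $C$ is transitive, then $B_t(C)\le2(N+1)^{2R(C)t}$.
\item[{\rm(b)}] Suppose that $C$ is orthogonal to $A^{\odot(n-1)}$, where $A$ is separating and $n\ge1$. If $k\ge n$ and $2^k\ge4t$, then
\[
\log_2B_t(C)\le1+\lceil8\ln(2N)\rceil\sum_{j=0}^{k-n}\binom kj.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Move an information set of $C$ by a random automorphism. By Markov's inequality, a word of weight at most $t$ has at most $2R(C)t$ ones in the resulting set with probability at least $1/2$. So some information set has this property for at least half of these words. They are determined by their restrictions to it, for which there are at most $(N+1)^{2R(C)t}$ possibilities.

(b) Let $\wt(c)\le t$, and let $a\in A^k$ be uniformly random. We have $\pi_a(c)(a(i))=c_i$ unless $F_a(i)$ contains a point of $\supp c$ other than $i$. By Proposition~\ref{prop:fiber}(a), this exception has probability at most $t2^{-k}\le1/4$. Take $\nu=\lceil8\ln(2N)\rceil$ independent tuples. By Hoeffding's inequality, a majority of them give the value $c_i$ except with probability $e^{-\nu/8}\le1/(2N)$. So the majority rule recovers all of $c$ from its $\nu$ projections with probability at least $1/2$.

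Consequently, some choice of the tuples works for at least half of the words of weight at most $t$. These words have distinct lists of projections. By Proposition~\ref{prop:fiber}(c), each projection lies in $RM(k-n,k)$, and the bound follows.
\end{proof}

\begin{proposition}\label{prop:light}
Under the hypotheses of Theorem~\ref{thm:main}, $d_r\to\infty$ and $\log B_{Ld_r}(C_W(r))=o(d_r)$ for every fixed $L\ge1$.
\end{proposition}
\begin{proof}
By (C3), (C4) and Hoeffding's inequality, $\Pr(|\des(w)-m/2|\ge m^{2/3})\le2e^{-2m^{1/3}}$. Since $R_r\le1-\varepsilon$, we get $r\le m/2+m^{2/3}$ for large $m$. Hence $d_r\ge2^{m-r}\to\infty$.

If $r\le m/2-m^{2/3}$, then $R_r\le2e^{-2m^{1/3}}$. By (C5), $R_r\log(N+1)\to0$, and Lemma~\ref{lem:count}(a) gives the claim.

In the remaining case, $n:=m-r$ satisfies $|n-m/2|\le m^{2/3}$. We show that
\begin{equation}\label{eq:dr}
n\le\log_2d_r\le n+O(m^{2/3}).
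\end{equation}
The lower bound is in (C2). By (C5), $S$ splits into two sets $S_0,S_1$ of pairwise commuting generators with $|S_0|\ge m/2$. If $n\le|S_0|$, then $d_r=2^n$. Otherwise $|S_1|>r$ and $l:=n-|S_0|\le m^{2/3}$. In the Coxeter graph, each vertex of $S_1$ shares a neighbor with at most six others. For large $m$ we have $r/7\ge l$, so we can greedily pick a set $K\subseteq S_1$ of $l$ vertices, no two of which share a neighbor. The set $J=S_0\cup K$ has $n$ elements, and its graph consists of isolated vertices and $l$ stars with at most four vertices each. The group of each star has order bounded in terms of $M$. Hence $|W_J|\le2^{n+O(l)}$, which proves \eqref{eq:dr}.

By (C2) and Proposition~\ref{prop:poly}, the code $C_W(r)$ is orthogonal to $C_W(1)^{\odot(n-1)}$. Apply Lemma~\ref{lem:count}(b) with $k=\lceil\log_2(4Ld_r)\rceil$. By \eqref{eq:dr} we have $0\le k-n=O(m^{2/3})$, so
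\[
\log_2B_{Ld_r}(C_W(r))\le1+O(m\log m)\,(k+1)^{k-n}=2^{o(m)}.
\]
This is $o(d_r)$, because $d_r\ge2^{m/2-m^{2/3}}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $Z=Z(Q)\in(0,1)$. Take $Q'$ and $\gamma$ from Proposition~\ref{prop:far} with $\eta=\varepsilon/2$. Since $R_r\le\capa(Q')-\varepsilon/2$, Corollary~\ref{cor:cap} gives $P_B(C_W(r),Q')\le1/16$ for large $m$. Fix an integer $L$ with $e^{-\gamma L}\le Z$.

Consider the decoder that computes $\widehat X$ and then returns a most likely codeword, for the channel $Q$, among those at distance less than $Ld_r$ from $\widehat X$. The word $X$ is missing from this list with probability at most $4Z^{d_r}$. If $X$ is on the list and the decoder fails, then $X+c$ is at least as likely as $X$ for some nonzero codeword $c$ of weight less than $2Ld_r$. Every such $c$ has weight at least $d_r$, by the distance theorem of \cite{BGX}. So (P3) and Proposition~\ref{prop:light} give
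\[
P_B(C_W(r),Q)\le\bigl(4+B_{2Ld_r}(C_W(r))\bigr)Z^{d_r}=Z^{(1+o(1))d_r}.
\]

For the lower bound, fix a codeword $c$ of weight $d_r$ and reveal the unordered pair $\{X,X+c\}$ to the receiver. This can only help, and it leaves the task of decoding a repetition code of length $d_r$. By (P3), $P_B(C_W(r),Q)\ge Z^{(1+o(1))d_r}$. All the error terms are bounded in terms of $Q,\varepsilon,M$ and $m$.
\end{proof}

\section{Other code families}\label{sec:other}

\subsection{Berman codes}
The dual Berman code $\mathcal C_n(r,m)$ is spanned by the binary functions on $\ZZ_n^m$ that depend on at most $r$ coordinates. Its dual is the Berman code $\mathcal B_n(r,m)$. Natarajan and Krishnan \cite{NK} proved that both families achieve the capacity of the erasure channel under bit decoding. They also observed that double transitivity is the one property used in \cite{RP} that these codes lack.

\begin{corollary}
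For each fixed $n\ge2$, the codes $\mathcal C_n(r,m)$ and $\mathcal B_n(r,m)$ achieve the capacity of every BMS channel under block decoding as $m\to\infty$.
\end{corollary}
\begin{proof}
Both codes are translation invariant. The code $A=\mathcal C_n(1,m)$ is separating, and $\mathcal C_n(r,m)=A^{\odot r}$. By duality, $\mathcal B_n(r,m)\odot A^{\odot k}\subseteq\mathcal B_n(r-k,m)$, where the right-hand side is the whole space if $k>r$. The rate of $\mathcal C_n(r,m)$ is the probability that a binomial variable with parameters $m$ and $1-1/n$ is at most $r$ \cite{NK}. As in Lemma~\ref{lem:rates}, multiplication by $A^{\odot k}$ therefore raises the rate of either code by at most $k/\sigma$, where now $\sigma^2=m(n-1)/n^2$. So \eqref{eq:cap} holds for both codes, with $N=n^m$.
\end{proof}

\subsection{Quantum Coxeter codes}
For $q<r$, the quantum Coxeter code of \cite{CB} is the CSS code whose $X$-stabilizers form $C_W(q)$ and whose $Z$-stabilizers form $C_W(m-r-1)$. Its rate is $R_r-R_q$. A Pauli channel applies to each qubit an independent copy of a random pair $(E_1,E_2)\in\FF_2^2$, consisting of a bit flip and a phase flip. Quantum Reed--Muller codes on these channels were studied in \cite{ASAU}.

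\begin{corollary}
Consider a Pauli channel with $H(E_1,E_2)<1$ and a sequence of finite Coxeter systems with bounded labels and $m\to\infty$. For suitable $q$ and $r$, the quantum Coxeter codes have vanishing block error probability and rate $1-H(E_1,E_2)-O(\log m/\sqrt m)$.
\end{corollary}
\begin{proof}
Let $r$ be maximal with $R_r\le1-H(E_1)-\varepsilon_W$, and let $q$ be minimal with $R_q\ge H(E_2\mid E_1)+\varepsilon_W$. Lemma~\ref{lem:rates} gives the stated rate.

The syndromes reveal the bit flips modulo $C_W(r)$ and the phase flips modulo $C_W(m-q-1)$. Finding the bit flips is equivalent to decoding $C_W(r)$ on the channel $x\mapsto x+E_1$, of capacity $1-H(E_1)$. Given the bit flips, finding the phase flips is equivalent to decoding $C_W(m-q-1)$ on the BMS channel $x\mapsto(x+E_2,E_1)$. This code has rate $1-R_q$, and this channel has capacity $1-H(E_2\mid E_1)$. Both steps succeed with probability tending to $1$, by Corollary~\ref{cor:cap}.
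\end{proof}

\subsection{Codes without symmetry}
Transitivity was used only to make the numbers $q_i$ equal. Without it, the votes still determine the conditional entropy of the codeword. For $U\subseteq\Omega$, let $C_U$ be the subcode of words supported in $U$.

\begin{theorem}\label{thm:nosym}
Let $C$ be any code, let $A$ be a separating code of the same length, let $k\ge1$, and put $\Delta=R(C\odot A^{\odot k})-R(C)$. For every BMS channel $Q$,
\[
0\le H(X\mid Y)-\max_{U\subseteq\Omega}\bigl(\dim C_U-|U|\capa(Q)\bigr)\le N\bigl(\Delta+(4k+2)2^{-k}\bigr).
\]
\end{theorem}
\begin{proof}
Given the bits outside $U$, the word $X$ is uniform on a coset of $C_U$. By the symmetry of the channel,
\begin{equation}\label{eq:short}
H(X\mid Y,X_{\Omega\setminus U})=\dim C_U-I(X';Y'),
\end{equation}
where $X'$ is uniform on $C_U$ and $Y'$ is its output. Since $I(X';Y')\le|U|\capa(Q)$, the lower bound follows.

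For $i\in U$, let $q_i(U)$ be the number $q_i$ of Lemma~\ref{lem:amp} for the code $C_U$ and the random set $F_a(i)\cap U$, with $a\in A^k$ uniform. Start with $U=\Omega$. As long as some $i\in U$ has $q_i(U)\ge4k2^{-k}$, remove one such $i$ from $U$. At that step, Lemma~\ref{lem:amp} and Fano's inequality give
\[
H(X_i\mid Y,X_{\Omega\setminus U})\le h(e^{-2k})\le2e^{-k}\le2\cdot2^{-k}.
\]
By the chain rule, $H(X\mid Y)$ exceeds the value of \eqref{eq:short} for the final set $U$ by at most $2N2^{-k}$.

It remains to bound $I(X';Y')$ for this set. The fiber code $(C_U)^a$ lies in $C\odot A^{\odot k}$ and meets $C$ exactly in $C_U$. So $C_U$ has codimension at most $N\Delta$ in it. The mutual information of the fiber code over $Q$ is $\sum_FI(X'_F;Y'_F)$, where $F$ runs over the intersections of the fibers with $U$. Conditioning on the coset of $C_U$ shows that this sum is at most $I(X';Y')+N\Delta$. Applying Lemma~\ref{lem:weak} to each $F$ and averaging over $a$, we obtain
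\[
I(X';Y')+N\Delta\ \ge\ |U|\capa(Q)-\sum_{i\in U}q_i(U)\ \ge\ |U|\capa(Q)-4kN2^{-k}.
\]
Substituting this into \eqref{eq:short} completes the proof.
\end{proof}

When $k\to\infty$ and $\Delta\to0$, the entropy $H(X\mid Y)$ thus depends on the channel only through its capacity, up to $o(N)$. In this sense such a code performs on every BMS channel as it does on the erasure channel.

\section{Concluding remarks}
Our decoders are not efficient, since a single vote sums over the projection of the code onto a large fiber. Decoding Coxeter codes near capacity in polynomial time remains open.

Corollary~\ref{cor:cap} gives vanishing bit error probability whenever $\sigma\to\infty$, whatever the labels. Remark~\ref{rem:labels} shows that capacity can be missed when $\sigma$ stays bounded, and we do not know exactly which sequences of this kind achieve it.

Finally, the proof of Proposition~\ref{prop:poly} uses only the way standard cosets intersect, and residues in a finite building intersect in the same way. Theorem~\ref{thm:schur} therefore applies to the residue codes discussed in \cite[Sec.~6]{BGX} whenever the building is chamber-transitive. To show that those codes achieve capacity, it is enough to prove that their dimension grows sufficiently slowly with the order.

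\end{document}
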